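# Canonical theta bases for Calabi–Yau varieties with maximal boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a basis, canonical up to individual scaling, of the functions on every affine log Calabi–Yau variety with maximal boundary, in every dimension. We do the same for Cox rings of Looijenga pairs with affine interior, and for ample line bundles on maximally degenerate algebraic families of Calabi–Yau varieties. The bases are valuatively independent and are indexed by lattice points of a finite polyhedral complex. On the Gross–Siebert mirror of a positive pair we recover the usual theta functions. The construction uses no mirror and no curve counts.

## 1. Introduction

We work over $\mathbb C$. Gross, Hacking and Keel conjectured that the functions on an affine log Calabi–Yau variety with maximal boundary have a canonical basis, generalizing the characters of a torus [GHK, Conj. 0.6]. The same is expected for Cox rings [KW] and for polarized maximal degenerations [GHS]. The best previous results are the following.

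* Theta bases exist on varieties *constructed* as mirrors or from wall structures [GHK, GHS, GS, KWY].
* Lai and Zhou [LZ] deduced the conjecture for affine surfaces. Keel and White [KW] treated Cox rings of surfaces with affine interior.
* Cluster varieties satisfying the full Fock–Goncharov conjecture have theta bases [GHKK]. These are valuatively independent [CMMM].
* Blum and Liu [BL] proved that valuatively independent bases exist in all dimensions. They show that such bases are not unique, and their method does not single one out.

We construct a canonical one.

A rational top form $\Omega$ is *logarithmic* if it has at most a simple pole along every divisor of every birational model. On a projective snc model, the monomial valuations at the strata of its polar divisor form a cone complex $\mathrm{Sk}$. As a set of valuations, $\mathrm{Sk}$ is independent of the model. We write $\mathrm{Sk}(\mathbb Z)$ for its integer-valued points. A basis $(b_q)$ is *valuatively independent* if
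$$v\Big(\sum c_qb_q\Big)=\min_{c_q\ne0}v(c_qb_q)\qquad\text{for all }v\in\mathrm{Sk}.$$

**Definition.** A *maximal affine log CY* is a normal affine $n$-fold $X=\operatorname{Spec}A$ with a logarithmic $n$-form $\Omega$ such that:

* $\Omega$ has no zeros on $X$ (poles are allowed), and $\dim\mathrm{Sk}=n$;
* $X=\bar X\setminus\operatorname{Supp}H$, where $\bar X$ is normal and projective, $H$ is an effective ample Cartier divisor, and $\Omega$ has a pole along each component of $H$.

Every smooth affine log Calabi–Yau variety with maximal boundary is an example (§2.2). In that case $X$ determines $\Omega$ up to a scalar.

**Theorem A.** *Every maximal affine log CY has a decomposition $A=\bigoplus_{q\in\Theta}\mathbb C\theta_q$ with the following properties.*

1. *It depends only on $(X,\mathbb C^*\Omega)$. In particular, isomorphisms carry theta lines to theta lines.*
2. *The basis $(\theta_q)$ is valuatively independent.*
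3. *The set $\Theta$ lies in the support $B$ of a finite rational fan of pure dimension $n$. It meets each cone $\sigma$ in a finitely generated monoid spanning $\sigma$. For $v\in\mathrm{Sk}(\mathbb Z)$, the function $q\mapsto v(\theta_q)$ is piecewise linear on $B$.*
4. *$X$ degenerates to a union of the toric varieties $\operatorname{Spec}\mathbb C[\Theta\cap\sigma]$, which with its induced boundary is semi-log-canonical (slc).*

**Corollary B.** *(a) Let $Y$ be smooth and projective. Let $D\in|-K_Y|$ have normal crossings and a zero-dimensional stratum, with $Y\setminus D$ affine. Then $\operatorname{Cox}(Y)$ has a homogeneous basis, canonical up to individual scaling. The basis of $H^0(Y,L)$ is indexed by $\Theta\cap P_L$ for a polyhedral complex $P_L$.*

*(b) Let $(Y,D)$ be a projective log canonical (lc) pair with $D$ reduced, $K_Y+D\sim0$ and $\dim\mathrm{Sk}=\dim Y$. For every ample $L$, the space $H^0(Y,L)$ has a canonical decomposition into lines.*

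**Theorem C.** *Let $(Y,L)$ be a smooth polarized family of projective $n$-folds with trivial canonical bundle over a punctured algebraic curve. Assume that its essential skeleton at the puncture has dimension $n$. Let $\bar K$ be the field of Puiseux series there. Then each $H^0(Y_{\bar K},L^d)$ has a canonical, valuatively independent decomposition into lines. After a finite base change, the family has a projective model whose special fibre is a reduced union of toric varieties with slc affine cone.*

Toric varieties are not assumed normal.

**Theorem D.** *Let $(Y,D)$ be a projective snc pair of dimension at least two with $K_Y+D\sim0$. Assume that $D$ is the support of an effective ample divisor and has a zero-dimensional stratum, and that intersections of its components are connected. Let $X$ be any fibre of the Gross–Siebert mirror family over the open torus of its base. Then $X$ is a maximal affine log CY, and the basis of Theorem A is its Gross–Siebert theta basis, up to scaling.*

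In particular, the Independence Conjecture ([KW], [KWY, Conj. 13.6]) holds for these Gross–Siebert theta functions.

I do not prove the double mirror conjecture. Outside Theorem D, I do not compare the basis with enumerative constructions, including that of [KW]. Section 8 shows that $\Theta$ cannot always be the set of integer tropical points of a mirror.

**Method.** On a torus, the coefficient of $z^r$ in $f$ is the residue of $fz^{-r}\Omega$. We construct a canonical formal substitute $e_r$ for $z^r$. First we degenerate $X$ to a union of toric varieties (§3). Near this union we require the $e_r$ to be piecewise multiplicative in $r$ and to put $\Omega$ in standard form. Order by order this is a transport equation on $B$, and it has exactly one solution (§4). The theta functions are dual to the residues of $fe_r^{-1}\Omega$ (§5).

The use of multi-parameter lc degenerations follows [BL]. Correcting coordinates order by order along rays is inspired by the wall structures of Kontsevich–Soibelman and Gross–Siebert. Reading the coefficient of $\theta_r$ near the ray through $r$ is an idea of [GHK, GHKK].

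## 2. Preliminaries

### 2.1 Quoted results

**(Q1)** [BL, Thm 1.2]. The sections of an ample line bundle on a projective lc Calabi–Yau pair have a valuatively independent basis. The same holds over $\mathbb C((\varpi))$ for families defined over an algebraic curve [BL, Thm 1.3 and the paragraphs following it].

**(Q2)** (Ambro, Fujino; see [K13, §§4.3, 7.1].) An lc pair has finitely many lc centres, and each is normal outside the smaller ones. Intersections of lc centres are unions of lc centres, and unions of lc centres are seminormal.

It follows that the scheme-theoretic intersection of two such unions $Z_1,Z_2$ is reduced. Indeed, if $f^2,f^3\in I_{Z_1}+I_{Z_2}$, seminormality makes $(f|_{Z_1},0)$ a function on $Z_1\cup Z_2$.

**(Q3)** Let $(E,\Delta_E)$ be lc and projective over an affine variety, with $K_E+\Delta_E\sim_{\mathbb Q}0$. For integral lc places $w_1,\dots,w_l$, the algebra
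$$\bigoplus_{j\ge0}\{g\in H^0(E,\mathcal O_E):\min_i w_i(g)\ge j\}$$
is finitely generated. To see this, extract the $w_i=c_i\operatorname{ord}_{E_i}$ on a $\mathbb Q$-factorial dlt modification. Subtract a small multiple of $\sum E_i/c_i$ from the boundary and apply [Bir, Thm 1.1].

**(Q4)** [K13, Thms 4.40, 4.45]. Let $Z$ be an lc centre. Let $(E,\Delta_E)$ be a stratum of a dlt modification, minimal among those dominating $Z$.

* The algebraic closure of $\mathbb C(Z)$ in $\mathbb C(E)$ is Galois over $\mathbb C(Z)$. Each Galois automorphism is induced by a crepant birational self-map of $(E,\Delta_E)$ over $Z$.
* If some zero-dimensional stratum of the modification maps into $Z$, then $E$ contains a zero-dimensional stratum.

**(Q5)** [K23, Thm 4.54]. Let $\mathcal X\to\mathbb A^l$ be flat, with $\mathcal X$ normal and $K_{\mathcal X}+\Delta$ $\mathbb Q$-Cartier. Then $(\mathcal X,\Delta+\sum\operatorname{div}t_j)$ is lc near the central fibre if and only if that fibre, with its induced boundary, is slc. An slc scheme is $S_2$ and is smooth or nodal in codimension one.

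### 2.2 Examples

Let $U$ be a smooth affine log Calabi–Yau variety with maximal boundary. Thus $\Omega$ is a volume form on $U$, $\dim\mathrm{Sk}=\dim U$, and $H^0(m(K_Y+D))=\mathbb C\Omega^m$ on an snc compactification $(Y,D)$. We may assume that $D$ is the support of an effective ample divisor $H_0$.

Put $E_0=\operatorname{div}\Omega+D$. Both $H_0$ and $E_0\sim_{\mathbb Q}K_Y+(D-\epsilon H_0)+\epsilon H_0$ are positive multiples of klt adjoint divisors with an ample part. So $\bigoplus_{j,l\ge0}H^0(jH_0+lE_0)$ is finitely generated [BCHM, Cor. 1.1.9]. So is its quotient $\bigoplus_j\bigcup_lH^0(jH_0+lE_0)$, whose Proj is the required $\bar X$.

The affine cone over $(Y,L)$ in Corollary B(b) is another example. It is compactified by the projective cone.

### 2.3 Rees algebras

Fix a maximal affine log CY $(X,\Omega)$. For $0\ne f\in A$, the function $f^{\rm trop}(v)=v(f)$ is piecewise linear. It is concave on each cone of an snc model dominating $\bar X$.

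By (Q1), each $H^0(\bar X,jH)\subset A$ has a valuatively independent basis. Such a basis contains a basis of $H^0((j-1)H)$, which can be replaced by any other valuatively independent one. So $A$ has a valuatively independent basis $(b_q)_{q\in\Theta}$, which we fix.

A *skeletal filtration* is a function $\psi=\min(v_1,\dots,v_l)$ on $A$, with $v_i\in\mathrm{Sk}(\mathbb Z)$. Write $\psi(q)=\psi(b_q)$. Call $\psi$ *proper* if it is negative on nonconstant functions and its Rees algebra is finitely generated. If $H=\sum h_iD_i$ and $h=\prod h_i$, then $\min_i(h/h_i)\operatorname{ord}_{D_i}$ is proper.

From now on $F$ is a finite set of skeletal filtrations containing a proper one, $\psi_0$. Put $\operatorname{wt}_F(q)=(\psi(q))_{\psi\in F}$ and
$$\mathcal A_F=\bigoplus_{\chi\in\mathbb Z^F}\{f\in A:\psi(f)\ge\chi_\psi\text{ for all }\psi\in F\}\,t^{-\chi}.$$
This algebra is free over $\mathbb C[t]=\mathbb C[t_\psi:\psi\in F]$, with basis $\tilde b_q=b_qt^{-\operatorname{wt}_F(q)}$. The torus $T=\mathbb G_m^F$ acts, giving $ft^{-\chi}$ weight $\chi$. Set
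$$\mathcal X_F=\operatorname{Spec}\mathcal A_F,\qquad X_F=\operatorname{Spec}\mathcal A_F/(t),\qquad\bar b_q=\tilde b_q|_{X_F}.$$
The form $\tilde\Omega=\Omega\wedge\bigwedge d\log t_\psi$ is logarithmic. Its skeleton consists of the $T$-invariant valuations
$$(v,a):\ \sum f_\chi t^{-\chi}\mapsto\min_\chi\big(v(f_\chi)-a\cdot\chi\big),\qquad v\in\mathrm{Sk},\ a\in\mathbb R^F.$$

**Lemma 2.1.** *The algebra $\mathcal A_F$ is normal and finitely generated. We have $-\operatorname{div}\tilde\Omega=\Delta_F+\sum\operatorname{div}t_\psi$ with $\Delta_F\ge0$, and this boundary is lc. The scheme $X_F$ is a reduced union of lc centres, is slc with its induced boundary, and has pure dimension $n$. Moreover:*

**(P)** *Some point $o$ lies in every nonempty closed invariant subset of $X_F$ and is the centre of an lc place of maximal rational rank.*

*Proof.* The algebra $\mathcal A_F$ is cut out of $A[t^{\pm1}]$ by the valuations $(v_i,\mathbf 1_\psi)$, where $\psi=\min v_i$ and $\mathbf 1_\psi$ is a coordinate vector. So it is normal, and every component of $\operatorname{div}t_\psi$ is one of these valuations. Along such a component, $t_\psi$ has order one and $\tilde\Omega$ has a simple pole. Given finite generation, the assertions before (P) follow from flatness, (Q2) and (Q5).

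We induct on $F$, starting with $\{\psi_0\}$. Suppose that $\mathcal A_F$ is generated by the $t_\psi$ and finitely many $\tilde b_q$ with $\psi_0(q)<0$. For fixed $v$, the valuation $(v,a)$ is positive on these generators if all $a_\psi>0$ and $a_{\psi_0}\gg0$. Taking $v$ trivial gives a positive grading, with vertex $o$. Taking $(v,a)$ general gives (P).

For a new filtration $\psi'=\min v_i$, choose one such integral $a$ for all the $v_i$. Up to regrading, $\mathcal A_{F\cup\{\psi'\}}$ is the extended Rees algebra of $\min_i(v_i,a)$ on $\mathcal A_F$. It is finitely generated by (Q3). ∎

## 3. Toric degenerations exist

**Theorem 3.1.** *For some $F$, the map $\operatorname{wt}_F:\Theta\to\mathbb Z^F$ is injective.*

We call such an $F$ *separating*.

A *stratum* is an lc centre $Z$ of $\mathcal X_F$ contained in $X_F$. It is the centre of some integral $(v,a)$. Define its *cell* by
$$S=\{q\in\Theta:v(q)=a\cdot\operatorname{wt}_F(q)\}.\tag{1}$$
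By valuative independence, the $\bar b_q$ with $q\in S$ form a basis of $R=\mathcal O(Z)$, and the others vanish on $Z$. Let $\Lambda_S$ and $\sigma_S$ be the lattice and the cone generated by $\operatorname{wt}_F(S)$. The *complexity* of $Z$ is
$$c(Z)=\dim Z-\operatorname{rk}\Lambda_S=\operatorname{trdeg}\mathbb C(Z)^T.$$
The weight spaces of $R$ have dimension at most one exactly when $c(Z)=0$. This holds as soon as their dimensions are bounded, because independent $g,h$ of equal weight give independent products $g^ih^{N-i}$.

**Lemma 3.2.** *Let $F'\supset F$. Then $S$ is a finite union of cells $S'$ of strata $Z'\subset X_{F'}$ with $\dim Z'=\dim Z$ and*
$$\operatorname{wt}_{F'}(S)\subset\Lambda_{S'}-\mathbb N^{F'\setminus F}.\tag{2}$$
*In particular $\Lambda_{S'}\to\Lambda_S$ is onto, and $c(Z')\le c(Z)$.*

*Proof.* Write $t'$ for the new variables. Let $\mathcal Z$ be the centre of $(v,a,0)$ on $\mathcal X_{F'}$. The domain $\mathcal O(\mathcal Z)\subset R[t'^{\pm1}]$ is free over $\mathbb C[t']$, with basis indexed by $S$. By (Q2), its central fibre is a reduced union of strata $Z'$. They have dimension $\dim Z$ by flatness.

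Invert the homogeneous elements that do not vanish on a given $Z'$. Then $(t')$ becomes the ideal of $Z'$. By Krull's intersection theorem, each $\tilde b_s$ with $s\in S$ has a nonzero class in some $(t')^j/(t')^{j+1}$. The weights of this module lie in the right side of (2). ∎

Call $Z'$ *bad* if $c(Z')=c(Z)$. Then $\Lambda_{S'}$ is the graph of linear functions $\xi_\psi:\Lambda_S\to\mathbb Z$, for $\psi\in F'$. In this case (2) says that
$$\psi(s)\le\xi_\psi(\operatorname{wt}_Fs)\quad\text{for }s\in S,\qquad\text{with equality for }s\in S'.\tag{3}$$

**Lemma 3.3.** *(a) If $Z'$ is bad, the span $R'\subset R$ of the $\bar b_q$, $q\in S'$, is a subring isomorphic to $\mathcal O(Z')$. It contains every homogeneous element of $R$ that is integral over it.*

*(b) Let $g_1,\dots,g_l\in\mathcal A_F$ be homogeneous and nonzero on $Z$. Every sufficiently large $F'$ has the following property. If $Z'$ is bad, $q\in S'$, and $g$ is a monomial in the $g_i$ of weight $N\operatorname{wt}_F(q)$, then*
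$$N\,w(\tilde b_q)\ge w(g)\quad\text{for every lc place }w\text{ of }\mathcal X_F.$$

*Proof.* (a) Let $R''\subset R$ be spanned by the $\bar b_s$ for which all the inequalities (3) are equalities. Since $\psi(ff')\ge\psi(f)+\psi(f')$, it is a subring. It equals the part of $\mathcal O(\mathcal Z)/(t')$ with weights in $\Lambda_{S'}$, so it surjects onto $\mathcal O(Z')$. It is a domain of transcendence degree at most $\dim Z'$. Hence the surjection is an isomorphism, and $R''=R'$.

A homogeneous $g\in R$ lies in $R'$ exactly when $g\,t'^{-\xi(\operatorname{wt}g)}\in\mathcal O(\mathcal Z)$. The ring $\mathcal O(\mathcal Z)$ is integrally closed in $R[t'^{\pm1}]$, because its quotient by $\prod t'_\psi$ is reduced by (Q2). This gives the last claim.

(b) Write $g_i=f_it^{-\chi_i}$ and $g=ft^{-N\operatorname{wt}_F(q)}$. Subdivide $\mathrm{Sk}$ so that all $f_i^{\rm trop}$ are linear on cones, and let $F'$ contain generators of the rays.

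Since $g|_Z\ne0$, the expansion of $f$ involves some $b_s$ with $s\in S$ and $\operatorname{wt}_F(s)=N\operatorname{wt}_F(q)$. By (3), $\psi(f)\le\psi(s)\le N\psi(q)$ for all $\psi\in F'$. On each cone $f^{\rm trop}$ is linear and $b_q^{\rm trop}$ is concave. Therefore $Nb_q^{\rm trop}\ge f^{\rm trop}$ on all of $\mathrm{Sk}$, which is the claim. ∎

Let $R^\nu$ denote the normalization of $R$.

**Lemma 3.4.** *If $c(Z)>0$, there is a $T$-invariant integral valuation $\mu$ of $\mathbb C(Z)$, nonnegative on $R$, such that:*

1. *$\mu$ is nontrivial on $\mathbb C(Z)^T$;*
2. *$\bigoplus_{j\ge0}\{g\in R^\nu:\mu(g)\ge j\}$ is finitely generated;*
3. *if $g,g'\in\mathcal A_F$ are nonzero on $Z$ and $w(g)\ge w(g')$ for all lc places $w$, then $\mu(g|_Z)\ge\mu(g'|_Z)$.*

*Proof.* Take $E$ as in (Q4). By (P), it contains a zero-dimensional stratum. A monomial valuation there with rationally independent weights has residue field $\mathbb C$, so it is nontrivial on $\mathbb C(Z)^T$. Perturb and rescale the weights to obtain an integral valuation $\mu$ satisfying (1).

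Extend $\mu$ to a monomial valuation $w_N$ of $\mathcal X_F$ by giving weight $N$ to the boundary divisors containing $E$. Then $w_N$ is an lc place, and $w_N(g)=\mu(g|_Z)$ for $N\gg0$ whenever $g|_Z\ne0$. This proves (3). Applying (3) to $g$ and its translates proves invariance.

Let $\Gamma$ be the Galois group in (Q4). Apply (Q3) to the translates of $\mu$ by crepant lifts of the elements of $\Gamma$. The resulting algebra is $\Gamma$-stable, and its ring of invariants is the algebra in (2). ∎

*Proof of Theorem 3.1.* Call a subset of $\Theta$ *tame* if some $\operatorname{wt}_{F'}$ has fibres of bounded size on it. Finite unions of tame sets are tame. We show that all cells, for all $F$, are tame, by lexicographic induction on $(\dim Z,c(Z))$. The case $c(Z)=0$ is clear. By Lemma 3.2, only bad strata need attention when we enlarge $F$.

Say that $Z$ has the *power property* if every homogeneous element of $R^\nu$ has a positive power in $R$.

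*Step 1. For large $F'$, every bad $Z'$ has the power property.*

The elements of $S$ with weight in a proper face of $\sigma_S$ form the cell of a smaller stratum. Indeed, if an integral functional $\eta\ge0$ on $\sigma_S$ defines the face, use the centre of $(Nv,Na-\eta)$ for $N\gg0$. By induction, we may assume that $\operatorname{wt}_{F'}$ has bounded fibres on all these cells.

Let $I\subset R$ be the ideal of the union of the smaller strata. Apply Lemma 3.3(b) to lifts of homogeneous generators of $R$ and of a homogeneous $0\ne g_0\in I$.

Let $Z'$ be bad, and let $0\ne g\in R'^\nu$ have weight $\chi$. It satisfies a homogeneous monic equation with coefficients in the weight spaces $R'_{j\chi}$, $j>0$.

* Suppose $\chi\in\partial\sigma_S$. These spaces have bounded dimension, hence dimension at most one. For $0\ne h\in R'_{j\chi}$, the ratio $g^j/h$ is then algebraic over $\mathbb C$. So $g^j\in R'$.
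* Suppose $\chi$ is in the relative interior of $\sigma_S$. A multiple of $\chi$ is the weight of a monomial divisible by $g_0$. Lemma 3.3(b), applied to places centred at the smaller strata, gives $R'_{j\chi}\subset I$ for $j>0$. So a power of $g$ lies in $IR^\nu$. Since $Z$ is normal outside $V(I)$, a further power lies in $R$. It lies in $R'$ by Lemma 3.3(a).

*Step 2. If $Z$ has the power property and $c(Z)>0$, then for large $F'$ no $Z'$ is bad.*

Take $\mu$ from Lemma 3.4 and bihomogeneous generators $h_i$ of the algebra in its part (2). For each $0\ne g\in R_\chi$, some monomial $h$ in the $h_i$ has weight $\chi$ and $\mu(h)\ge\mu(g)$. Choose $N$ with all $h_i^N\in R$, and apply Lemma 3.3(b) to lifts of these elements.

Suppose that $Z'$ is bad and that $q\in S'$ has weight $\chi$. Lemma 3.4(3) gives $\mu(\bar b_q)\ge\mu(g)$ for all $0\ne g\in R_\chi$. So $\mu$ is constant on each $R'_\chi\setminus0$, and hence trivial on $\mathbb C(Z')^T$. But $\mathbb C(Z)^T$ is algebraic over this field, because $c(Z')=c(Z)$. This contradicts Lemma 3.4(1).

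Apply Step 2 to each bad stratum left by Step 1. This writes $S$ as a finite union of cells of smaller complexity and completes the induction.

Thus $\Theta$ is tame. So for some $F$, the map $\operatorname{wt}_F$ is injective on the cell of each component of $X_F$. For each component, add to $F$ a valuation $v$ defining its cell as in (1). The enlarged weight determines membership in each of these cells, so it is injective. ∎

## 4. Canonical coordinates

Fix a separating $F$ and regard $\Theta$ as a subset of $\mathbb Z^F$. Each component of $X_F$ is now toric, and its monoid is its cell. The intersection of two cells is a submonoid whose complement in either is an ideal, so it is a face of both.

The cones of the cells therefore generate a fan $\Sigma$ of pure dimension $n$. Let $B$ be its support. Since $\psi_0<0$ on $B\setminus0$,
$$B\cap\mathbb N^F=\{0\}.\tag{4}$$

For $r\in\Theta$, put
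$$X(r)=\{\bar b_r\ne0\}\subset X_F,\qquad\mathcal O_k(r)=\mathcal A_F[\tilde b_r^{-1}]/(t)^{k+1},\qquad C_k=\mathbb C[t]/(t)^{k+1}.$$
The first two depend only on the smallest cone $\tau$ containing $r$, so we also write $X(\tau)$ and $\mathcal O_k(\tau)$. If $q,r$ lie in one cone, then $X(q+r)=X(q)\cap X(r)$.

### 4.1 Residues

For a maximal cone $\sigma$, the set $X(\sigma)$ is a torus. Call its character lattice $\Lambda_\sigma$. Lifting characters gives $\mathcal O_k(\sigma)\cong C_k[\Lambda_\sigma]$.

The divisor $\Delta_F$ misses $X(\sigma)$, by log canonicity and $T$-invariance. So $\Omega$ is a relative volume form near $X(\sigma)$, and it restricts to an invariant form on that torus. The top de Rham cohomology of $\mathcal O_k(\sigma)$ over $C_k$ is free of rank one, generated by $[\Omega]$. Define the weight-preserving map
$$\int_\sigma:\mathcal O_k(\sigma)\to C_k,\qquad[g\Omega]=\Big(\int_\sigma g\Big)[\Omega].$$

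**Lemma 4.1.** *For an $(n-1)$-dimensional cone $\rho$, the set $X(\rho)$ is either $\mathbb G_m^{n-1}\times\mathbb A^1$ or $\mathbb G_m^{n-1}\times\{xy=0\}$. For $g\in\mathcal O_k(r)$, the value $\int_\sigma g$ is the same for all maximal cones $\sigma\ni r$.*

*Proof.* Along the closed orbit of $X(\rho)$, the scheme $X_F$ is smooth or nodal. The smooth case gives the first model.

In the nodal case, the relative dualizing sheaf $\omega$ is invertible along the orbit, and $\Omega^{-1}$ is a regular section of $\omega^{-1}$. On each branch $\Omega$ is an invariant form, so it has a simple pole. Hence $\Omega$ generates $\omega$ there, and its residues on the two branches are opposite. If the branches belonged to one component, a torus element would exchange them and the residues would be equal. So there are two smooth components, which gives the second model.

A flat deformation of this model has the form
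$$\mathcal O_k(\rho)=P[x,y]/(xy-p),\qquad P=C_k[z_1^{\pm1},\dots,z_{n-1}^{\pm1}],\quad p\in P.$$
Write
$$g\Omega=\Big(h_0+\sum_{i>0}(h_ix^i+h_{-i}y^i)\Big)\,d\log z\wedge d\log x,\qquad h_i\in P.$$
On either chart, the class of $g\Omega$ is given by the constant term of $h_0$, up to a sign independent of $g$. So the two adjacent functionals agree. Finally, $X(r)$ is connected and $S_2$, hence connected in codimension one. ∎

We write $\int$ for the common value.

### 4.2 Frames

A *frame of order $k$* is a family of elements $e_r\in\mathcal O_k(r)$, for $r\in\Theta$, such that:

* $e_r$ has weight $r$ and reduces to $\bar b_r$ modulo $(t)$;
* for some finite rational fan $\Sigma'$ subdividing $\Sigma$, we have $e_qe_r\in\mathbb C^*e_{q+r}$ in $\mathcal O_k(q+r)$ whenever $q,r$ lie in one cone of $\Sigma'$.

Call the maximal cones of $\Sigma'$ *chambers*. A chamber $\kappa\subset\sigma$ gives monomial coordinates $z^u$, $u\in\Lambda_\sigma$, on $\mathcal O_k(\sigma)$, with $z^q\in\mathbb C^*e_q$ for $q\in\Theta\cap\kappa$. The frame is *unimodular* if
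$$\Omega\in\mathbb C^*\,d\log z_1\wedge\dots\wedge d\log z_n$$
in the coordinates of every chamber.

**Theorem 4.2.** *For each $k$ there is exactly one unimodular frame of order $k$.*

*Proof.* For $k=0$, take $e_r=\bar b_r$. Assume the result for $k-1$.

*Lifts.* Make $\Sigma'$ simplicial. Choose $q_i\in\Theta$ on each ray, and a homogeneous lift of each $e_{q_i}$ to order $k$. Write $Nr=\sum a_iq_i$ using the smallest cone of $\Sigma'$ containing $r$. Let $e_r$ be the unique lift of $\bar b_r$ with $e_r^N\in\mathbb C^*\prod e_{q_i}^{a_i}$. This is a frame lifting the given one.

In what follows, $m$ runs over the elements of $\mathbb N^F$ with $|m|=\sum m_\psi=k$. The other lifts are exactly the families
$$e_r\Big(1+\sum_mt^m\gamma_m(r)\Big),\tag{5}$$
where $\gamma_m(r)$ is a regular function of weight $m$ on $X(r)$, piecewise additive in $r$. The restriction of $\gamma_m$ to $X(\sigma)$ vanishes if $m\notin\Lambda_\sigma$. Otherwise it is a continuous piecewise linear function $\gamma_m^\sigma:\sigma\to\mathbb Cz^m$.

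*The equation.* In a chamber $\kappa$, write
$$\Omega=c\Big(1+\sum_mt^m\epsilon_m^\kappa\Big)\,d\log z,\qquad c\in\mathbb C^*,\quad\epsilon_m^\kappa\in\mathbb Cz^m.$$
For a linear function $\ell$, the substitution $z^u\mapsto z^u(1+\ell(u)t^mz^m)$ multiplies $d\log z$ by $1+\ell(m)t^mz^m$. So (5) is unimodular if and only if
$$\partial_m\gamma_m^\sigma=\epsilon_m\quad\text{almost everywhere on each }\sigma.\tag{6}$$
Here $\partial_m$ is the directional derivative, and $\epsilon_m$ is the function equal to $\epsilon_m^\kappa$ on $\kappa$.

*Uniqueness.* By (4), the ray $r+\mathbb R_{\ge0}m$ leaves $\sigma$ at a finite time $\lambda(r)$. The function $\lambda$ is continuous and piecewise linear on $\sigma$.

If $m$ points out of $\sigma$ along a facet $\rho$, then $z^m$ has a pole on the corresponding toric divisor. Regularity forces $\gamma_m^\sigma=0$ on $\rho$. Hence any solution satisfies, for general $r$,
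$$\gamma_m^\sigma(r)=-\int_0^{\lambda(r)}\epsilon_m(r+sm)\,ds.\tag{7}$$
This proves uniqueness. It remains to show that (7) defines a frame.

*The function $\epsilon_m$ does not jump across facets parallel to $m$.* Let chambers $\kappa,\kappa'$ share a facet parallel to $m\in\Lambda_\sigma$. They may lie in different cones of $\Sigma$. Write $m=q'-q$ with $q,q'\in\Theta$ on the common facet. If the facet meets the interior of $\sigma$, this is possible because $\Theta$ contains all lattice points deep inside $\sigma$. Otherwise it is possible by Lemma 4.1. Computing in $\kappa$ gives
$$\int e_q/e_{q'}=t^m\,\epsilon_m^\kappa\,\bar b_q/\bar b_{q'}.$$
By Lemma 4.1 the same formula holds for $\kappa'$. So $\epsilon_m^\kappa$ and $\epsilon_m^{\kappa'}$ are the same multiple of $\bar b_{q'}/\bar b_q$.

*Continuity.* Formula (7) is linear on each region of some rational hyperplane arrangement. It is continuous across hyperplanes transverse to $m$, since it is continuous along lines of direction $m$.

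Take a general point of a hyperplane parallel to $m$. Its segment of integration meets the codimension-two cones of $\Sigma'$, and the facets transverse to $m$, in finitely many points. At all other points of the segment, $\epsilon_m$ has the same limit from both sides. So the two limits of (7) agree, and $\gamma_m^\sigma$ extends continuously to $\sigma$. The same argument shows that $\gamma_m^\sigma$ and $\gamma_m^{\sigma'}$ agree on a common facet of $\sigma$ and $\sigma'$ parallel to $m$.

*Regularity.* For $r\in\Theta$, the values $\gamma_m^\sigma(r)$ with $\sigma\ni r$ define a rational function on $X(r)$. Consider the divisor of a facet $\rho\ni r$ of $\sigma$.

* If $m$ points inward along $\rho$, the function vanishes along this divisor on the component of $\sigma$.
* If $m$ points outward, then $\lambda(r)=0$, and the function is zero on that component.
* If $m$ is parallel to $\rho$, the function is regular on each branch. Its values on the two branches, if there are two, agree.

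By Lemma 4.1 the function is regular in codimension one. It is regular because $X(r)$ is $S_2$. Thus (5) is a unimodular frame. ∎

By uniqueness, these frames are compatible as $k$ grows.

## 5. Proofs of Theorem A and Corollary B

For $f\in A$ and $r\in\Theta$, choose $\chi\le r$ with $ft^{-\chi}\in\mathcal A_F$. Inequalities in $\mathbb Z^F$ are coordinatewise. By homogeneity, for $k\gg0$,
$$\int\frac{ft^{-\chi}}{e_r}=\theta_r^*(f)\,t^{r-\chi}\tag{8}$$
for a number $\theta_r^*(f)$ independent of $\chi$ and $k$.

If $\psi(f)>r_\psi$ for some $\psi$, the left side is divisible by $t_\psi^{r_\psi-\chi_\psi+1}$, so $\theta_r^*(f)=0$. Hence $\theta_r^*(b_q)=0$ unless $r\ge q$. Reduction modulo $(t)$ gives $\theta_q^*(b_q)=1$. For each $q$, only finitely many $r\in\Theta$ satisfy $r\ge q$. So there is a unique basis with
$$\theta_r^*(\theta_q)=\delta_{qr},\qquad\text{and it satisfies}\quad\theta_q\in b_q+\operatorname{span}\{b_r:r\ge q,\ r\ne q\}.\tag{9}$$
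By triangularity, it diagonalizes every filtration in $F$.

The algebra $\mathcal A_F$ and the lines $\mathbb C\bar b_r$ do not depend on the basis $(b_q)$. Rescaling $\bar b_r$ only rescales $e_r$. So the lines $\mathbb C\theta_q$ depend at most on $F$.

**Lemma 5.1.** *The lines $\mathbb C\theta_q$ do not depend on $F$.*

*Proof.* It suffices to compare separating sets $F\subset F'$. The projection $B_{F'}\to B_F$ maps cones into cones. It is bijective on rational points, since each has a multiple in $\Theta$. So it is a piecewise linear homeomorphism of finite fans, and its inverse is Lipschitz. In the $\ell^1$ norms,
$$|s-p|_{F'}\le C\,|s-p|_F\qquad(s,p\in\Theta).\tag{10}$$

Let $\pi:\mathcal A_{F'}\to\mathcal A_F$ set the extra variables equal to $1$. An element of weight $\chi$ in $(t)^j\mathcal A_{F'}[\tilde b_r^{-1}]$ is a combination of terms
$$t^m\tilde b_s/\tilde b_r^N,\qquad m=s-Nr-\chi,\quad|m|_{F'}\ge j.$$
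By (10), its image has order at least $(j-|\chi|)/C-|\chi|$. So $\pi$ extends to the $(t)$-adic completions of these localizations, weight by weight. The extensions commute with restriction and with the Jacobian
$$J(g_1,\dots,g_n)=dg_1\wedge\dots\wedge dg_n/\Omega.$$
Note that $J$ preserves both Rees algebras, by the formula for $\operatorname{div}\tilde\Omega$.

Let $e'$ be the frame for $F'$. By (10) in weight zero, $\pi(e'_r)$ reduces to $\bar b_r$. Unimodularity says that $J(e'_{q_1},\dots,e'_{q_n})/\prod e'_{q_i}$ is a nonzero constant for independent $q_i$ in a chamber. This condition and piecewise multiplicativity are congruences in weight zero. Their validity for $e'$ to order $Ck$ implies their validity for $\pi(e')$ to order $k$. Theorem 4.2 gives $\pi(e')=e$.

Over a maximal cone, to any order, $g-\int g$ is a $\mathbb C[t]$-combination of Jacobians, and $\int$ kills Jacobians. So $\pi$ also commutes with $\int$. The functionals (8) therefore agree. ∎

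This proves Theorem A(1). Each $v\in\mathrm{Sk}(\mathbb Z)$ belongs to some separating $F$. This gives (2) for integral $v$, and then for all $v$ by homogeneity and continuity. It also makes $q\mapsto v(\theta_q)$ a coordinate on $B_F$, which gives (3). For (4), restrict $\mathcal X_F$ to the diagonal line in $\mathbb A^F$. ∎

*Proof of Corollary B.* (a) As in [KW], let $G$ be the restriction of the universal torsor to $Y\setminus D$. It is smooth and affine. A fibre product of $\mathbb P^1$-bundles over $Y$ compactifies it with maximal normal crossings anticanonical boundary. So Theorem A applies to $G$.

The structure torus is connected and permutes the theta lines, so it fixes each of them. Thus the $\theta_q$ are homogeneous. Their degree is piecewise linear in $q$, because cocharacters of this torus give points of $\mathrm{Sk}$.

The ring $\operatorname{Cox}(Y)\subset\mathcal O(G)$ is defined by $\operatorname{ord}_{D_i}\ge0$, where $D_i$ runs over the preimages of the components of $D$. These valuations lie in $\mathrm{Sk}$. By valuative independence, $H^0(Y,L)$ has as basis the $\theta_q$ with $q$ in
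$$P_L=\{q\in B:\deg q=L,\ \operatorname{ord}_{D_i}(q)\ge0\text{ for all }i\}.$$

(b) Apply Theorem A to the affine cone. The basis is homogeneous for the same reason. ∎

## 6. Proof of Theorem C

Let $0\in C$ be the puncture and $\varpi$ a local parameter. We shrink $C$ freely and put $K=\mathbb C((\varpi))$. Let
$$A=\bigoplus_{d\ge0}H^0(Y,L^d).$$

There is an lc Calabi–Yau model over $C$ on which a power of $L$ extends to a relatively ample bundle [BL, §2.3]. After a finite base change and normalization, its special fibre is reduced, and the orders along its components are integer-valued on $A$. Let $\psi_0$ be the minimum of these orders. Then $\psi_0(\varpi)=1$, and its Rees algebra is finitely generated.

Let $\Omega_{\rm rel}$ be the wedge of a relative volume form of $Y$ with $d\log$ of the cone coordinate. Normalize it so that $\Omega=\Omega_{\rm rel}\wedge d\log\varpi$ has simple poles along the special fibre. Define $\mathrm{Sk}$ using models projective over $C$. It is the product of $\mathbb R\cdot\deg$ with the cone over the essential skeleton.

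In a skeletal filtration $\min v_i$, we require all $v_i(\varpi)$ to be equal. We take $F\supset\{\psi_0,\deg,-\deg\}$.

By (Q1), each $H^0(Y_K,L^d)$ has a valuatively independent $K$-basis. Since the essential skeleton is compact, approximation lets us take these bases $(b_i)$ inside $A$. The elements $\varpi^jb_i$, $j\in\mathbb Z$, replace the basis of §2. Expansions may now be $\varpi$-adically infinite, but they are finite modulo each power of $(t)$.

The algebra $\mathcal A_F$ contains the homogeneous unit
$$\tilde\varpi=\varpi t^{-\mathbf w},\qquad\mathbf w=(\psi(\varpi))_{\psi\in F}.$$
Since $\mathbf w_{\psi_0}=1$, the space $\mathcal X_F$ is the product of $\mathbb G_m$ and the slice $\{\tilde\varpi=1\}$. The slice is graded by $M=\mathbb Z^F/\mathbb Z\mathbf w$.

Properness of $\psi_0$ was used in three places: Lemma 2.1, equation (4), and the inversion (9). We replace each in turn.

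**Lemma 2.1 and §3.** The algebra for $\{\psi_0,\pm\deg\}$ is a polynomial ring over $\mathcal A_{\{\psi_0\}}$, so it is finitely generated. For the induction, take $a\ge0$ with $a\cdot\mathbf w=v(\varpi)$ and $a_{-\deg}\gg0$. Then $(v,a)$ is nonnegative on $\mathcal A_F$, and (Q3) applies as before.

On the slice, a general such $(v,a)$ has maximal rank and is centred at the vertex of the central fibre. So (P) holds on the slice. Lemma 3.4 holds there and extends to the product with $\mathbb G_m$. The rest of §3 is unchanged.

We obtain a separating $F$. Restrict the slice to the diagonal $t_\psi=\tau$, on which $\varpi=\tau^{|\mathbf w|}$, and take Proj. This is the model asserted in Theorem C.

**Section 4.** Work on the slice, with weights in $M$ and the form $\Omega_{\rm rel}$. The weight-zero part of $\mathbb C[[t]]$ is now $\mathbb C[[\varpi]]$. In the definition of unimodularity, allow the constant to be a unit of this ring.

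Let $\bar m\in M$ be the image of $m\in\mathbb N^F$. If $\bar m\in B$, then $m_{\deg}=-m_{-\deg}$, so $\bar m$ has degree zero and hence $\bar m=0$. Thus the proof of Theorem 4.2 applies to every $m$ with $\bar m\ne0$.

If $\bar m=0$, then $t^m=\varpi^j$. There is no equation to solve, and the freedom in $\gamma_m$ is removed by rescaling $e_r$ by $\exp(\gamma_m(r)\varpi^j)$. So compatible unimodular frames of all orders exist, and each $e_r$ is unique up to $\mathbb C[[\varpi]]^*$.

**Section 5.** Formula (8) now defines $K$-linear functionals. The filtrations $\pm\deg$ force $\theta_r^*$ to vanish in degrees other than $\deg r$. In each degree, the finite homogeneous matrix $(\int\tilde b_q/e_r)$ is the identity modulo $(t)$. Its inverse over $\mathbb C[[t]]$ gives a dual basis diagonalizing $F$.

Lemma 5.1 holds as before, with (10) applied to the preimages of the fans in $\mathbb R^F$ and $\mathbb R^{F'}$. This gives independence of $F$ and of the initial model. It also gives valuative independence.

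Changing $\varpi$ or the relative volume form only multiplies homogeneous elements and $\Omega_{\rm rel}$ by scalars. A further base change of degree $e$ adjoins $e$-th roots of $\tilde\varpi$ and of the $t_\psi$ to $\mathcal A_F$. The resulting ring is normal, because $\sum\operatorname{div}t_\psi$ is reduced. It is therefore the Rees algebra of the pulled-back filtrations. The central fibre of the slice is unchanged, and the frame pulls back to a unimodular frame. So the lines over $\bar K$ are independent of all choices. ∎

## 7. Proof of Theorem D

We use the following facts from [GS, Thms B and C] and [GHS, §§2–4].

* The mirror algebra has a basis $\vartheta_p$, indexed by the integer points of the cone complex $B_Y$ of $(Y,D)$. This complex is a pseudomanifold whose Stanley–Reisner ring is $S_2$.
* The construction is graded by contact orders with the components of $D$. Its central fibre is that Stanley–Reisner scheme.
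* To each finite order, outside codimension two, the family is glued from torus charts for the chambers of a wall structure, and from charts $xy=fz^{\beta}$ with $f$ a unit.
* The walls are rational cones. Crossing a wall has the form $z^u\mapsto z^uf^{\langle\nu,u\rangle}$, where $\nu$ is normal to the wall and the exponents of $f$ are tangent to it.
* In each chamber, $\vartheta_p$ is a sum over broken lines.

Let $X=\operatorname{Spec}A$ be the fibre given by a character $\zeta$ of the group of curve classes. Choose effective ample divisors $H_1,\dots,H_l$ with support $D$ that span the $\mathbb Q$-divisors supported on $D$. Set
$$\psi_j\Big(\sum c_p\vartheta_p\Big)=\min_{c_p\ne0}\big(-H_j(p)\big),\qquad F=\{\psi_1,\dots,\psi_l\}.$$
By the grading, the Rees algebra $\mathcal A$ of $F$ is the base change of the mirror algebra along $z^\beta\mapsto\zeta(\beta)\prod t_j^{H_j\cdot\beta}$. It is positively graded and finitely generated. Its central fibre $X_F$ is the Stanley–Reisner scheme, and the weight spaces of $\mathcal O(X_F)$ have dimension at most one.

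*The hypotheses of Theorem A.* By flatness and the contracting torus action, $\mathcal X=\operatorname{Spec}\mathcal A$ is reduced and $S_2$. Every invariant divisor on it meets $X_F$ in codimension at most one in $X_F$, so it meets one of the charts above. The formal charts are normal. Hence $\mathcal X$ is normal.

The residues of a volume form on $Y\setminus D$ orient $B_Y$. So the forms $d\log z$ glue to a generator $\Omega$ of the relative dualizing sheaf on the charts. The Jacobian of $n$ theta functions with respect to $\Omega$ extends across codimension two, by $S_2$. It is homogeneous, so it belongs to $\mathcal A$. Thus $\Omega$ is a rational form. The remark about invariant divisors gives $\operatorname{div}\tilde\Omega=-\sum\operatorname{div}t_j$.

The scheme $X_F$ is slc, because its normalization consists of affine spaces with their toric boundaries. By (Q5) and the contracting action, $(\mathcal X,\sum\operatorname{div}t_j)$ is lc.

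Every divisorial valuation $v$ of $\mathbb C(X)$ has an extension $(v,a)$ centred on $\mathcal X$, with the same log discrepancy. So $\Omega$ is logarithmic. The components of the reduced divisor $\operatorname{div}t_j$ exhibit $\psi_j$ as a skeletal filtration. The toric components of $X_F$ show that $\dim\mathrm{Sk}=n$. Finally, $\psi_1$ is proper, and Proj of its Rees algebra is the required $\bar X$. So $X$ is a maximal affine log CY and $F$ is separating.

*Comparison.* For $r\in B_Y(\mathbb Z)$, set $e_r=z^r$ in every chamber whose closure contains $r$. Walls containing $r$ fix $z^r$. So these elements glue outside codimension two, and they extend to $\mathcal O_k(r)$ by $S_2$. They form a unimodular frame, which must be the frame of Theorem 4.2.

Consequently, $\theta_r^*(\vartheta_p)$ is the coefficient of $z^r$ in the expansion of $\vartheta_p$ at a general point near $r$. Trace a broken line with final exponent $r$ backwards from that point. It runs in direction $r$ and stays inside its chamber, so it never bends. Hence $\theta_r^*(\vartheta_p)=\delta_{pr}$. By (9), $\vartheta_p=\theta_p$. ∎

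## 8. The index set need not be that of a mirror

Let $U=\mathbb G_m^3/\iota$, where $\iota(x,y,z)=(x^{-1},y^{-1},-z)$. The action is free and preserves the volume form. So $U$ is a smooth affine log Calabi–Yau threefold with maximal boundary. The nonzero functions
$$\big(x^ay^b+(-1)^cx^{-a}y^{-b}\big)z^c,$$
taken up to sign, form a valuatively independent basis. Hence
$$\Theta=\big((\mathbb Z^2/\pm)\times\mathbb Z\big)\setminus\{(0,0,c):c\text{ odd}\}.$$

Suppose that $\Theta$ were in bijection with $\mathrm{Sk}(V)(\mathbb Z)$ for some $V$, with each function $q\mapsto v(\theta_q)$, $v\in\mathrm{Sk}(U)(\mathbb Z)$, the tropicalization of a function on $V$. The Double Mirror, Symmetry and Independence statements in [KW] would together give such a bijection.

Then $|a|,|b|,|a+b|$ and $c$ would be piecewise linear on $\mathrm{Sk}(V)$. A fine unimodular subdivision would cover $(\mathbb R^2/\pm)\times\mathbb R$ by three-dimensional cones, each meeting $\Theta$ in a free monoid. Each such monoid generates $\mathbb Z^3$, so it contains all lattice points of its cone. A cone containing $(0,0,2)$ would give $(0,0,1)\in\Theta$, which is false.

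So these three statements cannot all hold for $U$, whichever variety is taken as its mirror. Theorem A still gives $U$ a canonical basis.
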